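\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\cL}{\mathcal L}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Striped ground states in biomembranes]{Striped ground states of a phase-field model for biomembranes:\\ A calibration approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ground states of the Komura--Shimokawa--Andelman energy of a two-phase membrane with the symmetric double-obstacle potential, for all values of the interface width, the surface tension, the bending rigidity and the coupling strength. Below a critical coupling, the ground states are homogeneous. Above it, the energy density on every flat torus of dimension two or three is bounded from below by that of one periodic stripe pattern, and only rigid motions of this pattern attain the bound. As a consequence, lamellae minimize the diffuse-interface Ohta--Kawasaki energy with double-obstacle potential at symmetric composition, at every segregation strength beyond onset. The proof is not perturbative. We build two null Lagrangians from a field of one-dimensional extremals and use Riccati inequalities to show that they form a calibration.
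\end{abstract}

\maketitle

\section{Introduction}

Lipid bilayers with two phases form stripes and dots. To explain this, Komura, Shimokawa and Andelman \cite{KSA} coupled the composition $u$ of the membrane to its height $h$ through the energy
\begin{equation}\label{F}
F(u,h)=\int_\Omega\Big(\frac1\eps W_0(u)+\frac\eps2|\nabla u|^2+\frac\sigma2|\nabla h|^2+\frac\kappa2|\Delta h|^2-\Lambda\nabla h\cdot\nabla u\Big)\,dx .
\end{equation}
Here $\Omega$ is a flat torus and $W_0$ is a double-well potential. The positive constants $\eps,\sigma,\kappa,\Lambda$ measure interface width, tension, bending rigidity and coupling. Knopf, Pe\v si\'c and Trautwein \cite{KPT} studied the well-posedness of a gradient flow of \eqref{F}, allowing for matrix-valued $\sigma,\Lambda$ and for singular potentials. One of their three model potentials is the double-obstacle potential
\begin{equation}\label{obst}
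W_0(s)=-a_2s^2\quad\text{for }|s|\le1,\qquad W_0(s)=+\infty\quad\text{for }|s|>1,\qquad a_2>0,
\end{equation}
written here in its symmetric form. The analysis in \cite{KSA} predicts stripes when the two phases occupy equal areas. The simulations in \cite{KPT} produce stripes, dots and snake-like patterns, which leaves open which pattern has the least energy.

Rigorous results on \eqref{F} concern scaling laws for the minimal energy \cite{GPZ} and $\Gamma$-limits for weak coupling \cite{FHLZ,BKM}. For related energies, periodicity of minimizers is known in one dimension \cite{Mu,GLL}. In higher dimensions, Daneri and Runa \cite{DR} obtained stripes for an isotropic sharp-interface model near its critical coupling. Diffuse interfaces were treated in \cite{DKR}, for an energy without rotational symmetry and with small parameters. The closest result to ours is due to Reggiani \cite{Reg}, who proved that lamellae minimize the sharp-interface Ohta--Kawasaki and Yukawa energies at symmetric composition in dimensions $2\le d\le7$. His Fourier argument uses that $u$ takes only two values. For a diffuse interface, the profile of the stripes is itself unknown and reacts to the curvature of its level sets.

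\textbf{Outline of the main results.}
Theorem~\ref{main} identifies the ground states of \eqref{F}--\eqref{obst} for all parameter values in dimensions two and three. They are homogeneous below a critical coupling and periodic stripes above it. Corollary~\ref{aniso} covers a class of the anisotropic energies of \cite{KPT}. Corollary~\ref{OK} shows that lamellae minimize the diffuse-interface Ohta--Kawasaki energy \cite{OhKa} with double-obstacle potential, from weak to strong segregation.

The proof adds two null Lagrangians to the energy density. The first is the Hilbert integral of a Weierstrass field of one-dimensional extremals (see \cite{GH}). It leaves an error that is linear in the mean curvature of the level sets of $h$. The second is made of $2\times2$ minors and cancels this error. Its coefficient is obtained by integrating the stress $|h'|^2-|u'|^2$ twice along the extremals. The main work is to show that the remaining quadratic form is nonnegative. Calibrations made of divergences and minors have recently been used for magnetic skyrmions \cite{DMSS,Li}.

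\textbf{Structure of the paper.}
Section~\ref{sec:pre} fixes the setting and introduces the one-dimensional problem. Section~\ref{sec:cal} reduces the lower bound to pointwise inequalities for two functions of two variables. The results are stated in Section~\ref{sec:res} and proved in Section~\ref{sec:proofs}.

\section{Notations, assumptions and preliminaries}\label{sec:pre}

\subsection{General assumptions}
\begin{enumerate}[label=\textbf{(A\arabic*)},leftmargin=*]
\item The domain $\Omega=\R^d/\Gamma$ is a flat torus, where $d\in\{2,3\}$ and $\Gamma$ is any lattice. We write $\mean{\cdot}$ for the mean over $\Omega$.
\item A pair $(u,h)\in H^1(\Omega)\times H^2(\Omega)$ is \emph{admissible} if $|u|\le1$.
\item The function $W\in C^\infty(\R)$ is even. Either $W$ is concave on $[-1,1]$, in which case we set $\alpha=0$, or $W(s)=\frac\alpha2s^2$ with $\alpha>0$.
\end{enumerate}
For $\lambda\ge0$ and admissible pairs we consider
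\begin{equation}\label{E}
E_\lambda(u,h)=\mean{W(u)+\tfrac12|\nabla u|^2+\tfrac12|\nabla h|^2+\tfrac12|\Delta h|^2-\lambda\nabla h\cdot\nabla u}.
\end{equation}
If lengths are measured in units of $\sqrt{\kappa/\sigma}$ and heights in units of $\sqrt{\eps/\sigma}$, then the energy \eqref{F}--\eqref{obst} per unit volume equals $\frac{\eps\sigma}{\kappa}E_\lambda$, with
\[
\lambda=\frac{\Lambda}{\sqrt{\eps\sigma}},\qquad W(s)=-\frac{\kappa a_2}{\eps^2\sigma}s^2 .
\]
The convex case in (A3) is needed for the Ohta--Kawasaki energy. Minimizing over $h$ in Fourier variables gives
\begin{equation}\label{fourier}
\min_hE_\lambda(u,h)=\mean{W(u)}+\frac12\sum_{\zeta}\Big(|\zeta|^2-\frac{\lambda^2|\zeta|^2}{1+|\zeta|^2}\Big)|\hat u_\zeta|^2\ \ge\ \mean{W(u)-\tfrac12(\lambda-1)_+^2u^2}.
\end{equation}
The least energy of a constant pair is $e_{\rm hom}=\min_{[-1,1]}W$.

\subsection{The one-dimensional problem}
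For a path $m=(p,u)$ in $\R^2$, where $p$ stands for $-h'$, put
\[
\cL=\tfrac12|m'|^2+\tfrac12p^2+\lambda pu'+W(u).
\]
A \emph{profile} of length $\ell>0$ is a path $m\in H^1(0,\ell;\R^2)$ with $m(0)=(0,1)$, $u(\ell)=0$ and $u'\le0$. We extend $u$ evenly about $0$ and oddly about $\ell$, and $p$ oddly about $0$ and evenly about $\ell$. With $h=-\int p$, this gives a $4\ell$-periodic pair $(u,h)$ of mean energy $\ell^{-1}\int_0^\ell\cL$. The \emph{stripes} with profile $m$ are the pairs
\[
x\mapsto\big(u(n\cdot x+c_1),\,h(n\cdot x+c_1)+c_2\big),\qquad |n|=1,\quad c_1,c_2\in\R .
\]
Let $e_{\rm str}(\lambda)$ be the infimum of $\ell^{-1}\int_0^\ell\cL$ over all profiles of all lengths. For a level $e<e_{\rm hom}$ we write
\[
R(u)=\sqrt{2(W(u)-e)},\qquad \rho=\frac{dR}{du},\qquad V(p,u)=\sqrt{p^2+R(u)^2}.
\]
Then $\cL-e=\frac12|m'|^2+\lambda pu'+\frac12V^2$.

\begin{lemma}\label{oneD}
The function $e_{\rm str}$ is continuous. There is $\lambda_c\ge1+\sqrt\alpha$ such that $e_{\rm str}(\lambda_c)=e_{\rm hom}$, and $e_{\rm str}(\lambda)<e_{\rm hom}$ exactly for $\lambda>\lambda_c$. For $\lambda>\lambda_c$ and $e=e_{\rm str}(\lambda)$ the following holds.
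\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item The infimum $e$ is attained by a profile with $p>0$ on $(0,\ell]$.
\item On $[0,1]$ we have $\rho_+<\lambda-1$, and $u\mapsto u/V(p,u)$ is nondecreasing.
\item If an $H^1$ path with $u'\le0$ leads from $(0,1)$ to a point with $u=u_0\in[0,1)$, then $\int(\cL-e)\ge0$. The inequality is strict if $u_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As an infimum of affine functions, $e_{\rm str}$ is concave in $\lambda$. It is even (replace $p$ by $-p$), finite by \eqref{fourier}, and tends to $-\infty$. By \eqref{fourier}, $e_{\rm str}\ge e_{\rm hom}$ for $0\le\lambda\le1+\sqrt\alpha$. This gives $\lambda_c$.

(i) Every profile satisfies $\|p\|_\infty\le\|p\|_{H^1}$ and $\int|u'|=1$. Hence
\[
\int_0^\ell\cL\ \ge\ e_{\rm hom}\ell+\tfrac12\|u'\|_{L^2}^2+\tfrac14\|p\|_{H^1}^2-\lambda^2,\qquad \|u'\|_{L^2}^2\ge\ell^{-1}.
\]
Since $e<e_{\rm hom}$, the quantities $\ell$, $\ell^{-1}$ and $\|m\|_{H^1}$ are bounded along a minimizing sequence, so a minimizer exists. It solves $-p''+p=-\lambda u'\ge0$ with $p(0)=p'(\ell)=0$, and therefore $p>0$ on $(0,\ell]$.

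(ii) If $W$ is concave, then $\rho\le0$. If $W=\frac\alpha2u^2$, then $R^2=\alpha u^2+2|e|$ and $\rho<\sqrt\alpha<\lambda-1$. Both claims follow.

(iii) Let $\mu=1/(1-u_0)$. Then $(\mu p,\tilde u)$ with $\tilde u=1-\mu(1-u)$ is a profile, so $\int(\cL-e)\ge0$ along it. It therefore suffices to show that $R(\tilde u)<\mu R(u)$ when $\mu>1$. If $W$ is concave, then so is $R$, and $\mu R(u)\ge R(\tilde u)+(\mu-1)R(1)$. Otherwise $R$ is increasing on $[0,1]$ and $\tilde u\le u$.
\end{proof}

\section{The calibration inequality}\label{sec:cal}

Fix $e<e_{\rm hom}$. To functions $Z,H$ of $(p,u)\in[0,\infty)\times[-1,1]$ we associate
\begin{equation}\label{defs}
X=(Z_p,\,Z_u-\lambda p),\qquad g=\frac H{p^2},\qquad k=\frac{H_p}p,\qquad j=-\frac{H_u}p,\qquad \xi=(1-k,\,j)
\end{equation}
and the quadratic polynomial
\begin{equation}\label{q}
q(T)=(k-k^2-j^2)\,T^2+2\Big(X\cdot\xi-\frac Zp\Big)T+V^2-|X|^2 .
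\end{equation}

\begin{definition}
A pair $(Z,H)$ of locally Lipschitz functions vanishing on $\{p=0\}$ is a \emph{calibration} at level $e$ if, almost everywhere,
\[
0\le g\le k\qquad\text{and}\qquad q(T)\ge0\quad\text{for all }T\in\R .
\]
It is \emph{strict} if every point with $p>0$ has a neighborhood on which $\min\{g,k-g\}$ or $\inf_Tq(T)$ has a positive essential infimum.
\end{definition}

\begin{prop}\label{cal}
If there is a calibration at level $e$, then $E_\lambda\ge e$ for all admissible pairs on all tori. If it is strict, then every pair with $E_\lambda(u,h)=e$ is a function of $n\cdot x$ for some unit vector $n$.
\end{prop}

\begin{proof}
By adding a dummy variable we may assume $d=3$.

\step{Step 1: A pointwise identity.}
Put $\bp=-\nabla h$, $p=|\bp|$ and $n=\bp/p$. Since $\mean{|\Delta h|^2}=\mean{|\nabla\bp|^2}$, we have $E_\lambda-e=\mean f$ with
\[
f=\tfrac12|\nabla\bp|^2+\tfrac12|\nabla u|^2+\lambda\,\bp\cdot\nabla u+\tfrac12V^2 .
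\]
With respect to the splitting $\R^3=\R n\oplus n^\perp$, write
\[
\nabla\bp=\begin{pmatrix}z_1&b^\top\\ b&S\end{pmatrix},\qquad \nabla u=(z_2,\beta),\qquad z=(z_1,z_2),\qquad T=\tr S,\qquad S^\circ=S-\tfrac T2I .
\]
Then $\nabla p=(z_1,b)$ and $\Div n=T/p$. Define
\[
\Phi(\bp,u)=Z(p,u)\,n,\qquad \Psi(\bp,u)=\big(\tfrac12-g\big)\bp,\qquad \mathcal N=\Div\Psi\,\Div\bp-\tr(\nabla\Psi\,\nabla\bp).
\]
Using $p\,g_p=k-2g$ and $p\,g_u=-j$, the chain rule gives
\[
\Div\Phi=Z_pz_1+Z_uz_2+\frac ZpT,\qquad
\mathcal N=T\,\xi\cdot z-(1-k)|b|^2-j\,b\cdot\beta+\big(\tfrac12-g\big)\big(T^2-|S|^2\big).
\]
We insert $|S|^2=\frac12T^2+|S^\circ|^2$ and complete the squares:
\begin{equation}\label{identity}
\begin{split}
f-\Div\Phi+\mathcal N={}&\tfrac12|z-X+T\xi|^2+\tfrac12|\beta-jb|^2+\big(k-\tfrac12j^2\big)|b|^2\\
&+g|S^\circ|^2+\tfrac12(k-g)T^2+\tfrac12q(T).
\end{split}
\end{equation}
For a calibration, $q\ge0$ implies $k^2+j^2\le k$, so every term on the right is nonnegative. Thus
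\begin{equation}\label{pointwise}
f-c(p,u)\min\{1,|S|^2+|b|^2\}\ \ge\ \Div\Phi-\mathcal N
\end{equation}
holds with $c=0$. For a strict calibration, a partition of unity gives \eqref{pointwise} with a continuous function $c$ such that $0<c\le\min\{1,p\}$ on $\{p>0\}$.

\step{Step 2: Integration.}
The maps $\Phi$ and $\Psi$ are locally Lipschitz on $\R^3\times[-1,1]$, because $Z(0,u)=0$ and $g,k,j$ are bounded. For fixed values of $(\nabla\bp,\nabla u)$, inequality \eqref{pointwise} holds for almost every $(\bp,u)$. Its left-hand side is continuous in all variables. Its right-hand side is linear in the derivatives of $\Phi$ and $\Psi$ with respect to $(\bp,u)$, with coefficients that depend only on $(\nabla\bp,\nabla u)$. Hence \eqref{pointwise} remains true for mollifications of $\Phi$ and $\Psi$, up to an error that tends to zero locally uniformly.

For smooth maps, $\Div\Phi$ and $\mathcal N$ have mean zero, as one sees by integrating by parts. We obtain
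\begin{equation}\label{excess}
E_\lambda(u,h)-e\ \ge\ \mean{c(p,u)\min\{1,|S|^2+|b|^2\}}
\end{equation}
for smooth pairs with $|u|<1$. By density it holds for all admissible pairs.

\step{Step 3: Equality.}
A pair with $E_\lambda=e$ is a minimizer, so $h-\Delta h-\lambda u$ is constant and $h\in H^3(\Omega)\subset C^1(\Omega)$. By \eqref{excess}, $S$ and $b$ vanish almost everywhere on the open set $\{\bp\ne0\}\subset\R^3$. This means that $n$ is constant on each of its components. There, $h$ and $\bp$ are locally constant along the planes orthogonal to $n$. By continuity of $\bp$, each component is a union of entire planes. Nonparallel planes intersect, so all these planes are parallel. Hence $h$ depends on one variable only, and so does $u$. Note here that $\lambda>0$, because $e<e_{\rm hom}$.
\end{proof}

The following computation will be used where $Z$ is linear in $p$.

\begin{lemma}\label{linear}
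Let $Z=\phi(u)p$ near a point, and put $\bar w=\lambda-\phi_u$, $N=V^2-\phi^2$ and $\Sigma=N-\bar w^2p^2$. Suppose that at this point
\[
N>0,\qquad \Sigma\ge0,\qquad j=-\frac{k\bar w\phi p}{N},\qquad 0\le Q:=\frac{kV^2}{N}\le1 .
\]
Then $q(T)\ge(1-Q)\Sigma$ for all $T$.
\end{lemma}

\begin{proof}
We have $X=(\phi,-\bar wp)$. With $B=k\phi/N$,
\[
V^2-|X|^2=\Sigma,\qquad X\cdot\xi-\phi=-B\Sigma,\qquad k-k^2-j^2=k(1-Q)+B^2\Sigma .
\]
So $q(T)=k(1-Q)T^2+\Sigma(1-BT)^2$. Since $B^2\Sigma\le kQ$, the minimum over $T$ is at least $(1-Q)\Sigma$.
\end{proof}

\section{Mathematical analysis}

\subsection{Main results}\label{sec:res}

\begin{theo}\label{main}
Assume \textnormal{(A1)--(A3)}, and let $\lambda_c$ be as in Lemma~\ref{oneD}. Every admissible pair satisfies
\[
E_\lambda(u,h)\ \ge\ \min\{e_{\rm hom},\,e_{\rm str}(\lambda)\}.
\]
More precisely:
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
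\item If $\lambda>\lambda_c$, then $e_{\rm str}(\lambda)$ is attained by exactly one profile $m_*$, of length $\ell_*$. Equality $E_\lambda(u,h)=e_{\rm str}(\lambda)$ holds if and only if $(u,h)$ consists of stripes with profile $m_*$.
\item If $\lambda\le\lambda_c$, then
\[
E_\lambda(u,h)-e_{\rm hom}\ \ge\ \Big(1-\frac{\lambda}{\lambda_c}\Big)\big(E_0(u,h)-e_{\rm hom}\big).
\]
In particular, all minimizers are constant for $\lambda<\lambda_c$.
\end{enumerate}
\end{theo}

\begin{remark}
Neither $\lambda_c$ nor $m_*$ depends on $\Omega$. The stripes in (i) are $\Gamma$-periodic exactly when $n\cdot\Gamma\subset4\ell_*\mathbb Z$. On every torus that admits such a direction $n$, they are the only minimizers. This is true both with and without the constraint $\mean u=0$, which the gradient flow of \cite{KPT} preserves.

On a cube of large side $L$, the minimum is $e_{\rm str}+O(L^{-2})$. Indeed, the mean energy of $m_*(\cdot/\mu)$ is smooth in $\mu$ and minimal at $\mu=1$. So $e_{\rm str}$ is the ground state energy density in the thermodynamic limit.
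\end{remark}

In \cite{KPT}, the terms $\sigma|\nabla h|^2$ and $\Lambda\nabla h\cdot\nabla u$ in \eqref{F} are replaced by $\mathsf G\nabla h\cdot\nabla h$ and $\mathsf L\nabla h\cdot\nabla u$, with symmetric positive definite matrices $\mathsf G$ and $\mathsf L$.

\begin{corol}\label{aniso}
Let $W_0$ be given by \eqref{obst}. Suppose that one unit vector $n$ maximizes both $\mathsf L\nu\cdot\nu$ and $(\mathsf L\nu\cdot\nu)^2/(\mathsf G\nu\cdot\nu)$ over $|\nu|=1$. This holds, for instance, if one of the matrices is a multiple of the identity. Then the least energy per unit volume over all tori equals that of the isotropic model with $\sigma=\mathsf Gn\cdot n$ and $\Lambda=\mathsf Ln\cdot n$. It is attained by the same constants, or by the same stripes with normal $n$.
\end{corol}

For $\theta,\gamma>0$, $\delta\ge0$ and $u\in H^1(\Omega)$ with $|u|\le1$, the Ohta--Kawasaki energy with screening $\delta$ is
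\[
\mathcal E_\delta(u)=\mean{\tfrac12|\nabla u|^2-\tfrac\theta2u^2+\tfrac\gamma2\,u\,(\delta^2-\Delta)^{-1}u}.
\]
For $\delta=0$ we require $\mean u=0$. For $\delta>0$, after rescaling lengths by $\delta$, formula \eqref{fourier} shows that
\begin{equation}\label{yukawa}
\mathcal E_\delta=\delta^2\min_hE_\lambda\qquad\text{with}\qquad \lambda^2=\gamma\delta^{-4},\quad W(s)=\tfrac12(\lambda^2-\theta\delta^{-2})s^2 .
\end{equation}
Theorem~\ref{main} therefore applies directly to all screened energies. In the unscreened case we obtain the following.

\begin{corol}\label{OK}
If $\theta\le2\sqrt\gamma$, then $u=0$ minimizes $\mathcal E_0$. If $\theta>2\sqrt\gamma$, there is a periodic function $u_*$ of one variable with mean zero such that $\mathcal E_0(u)\ge\mathcal E_0(u_*)$ for every admissible $u$ on every flat torus of dimension two or three.
\end{corol}

\begin{remark}
The constraint $|u|\le1$ and the symmetry of $W$ are used in an essential way. We do not treat the quartic or the Flory--Huggins potential, nor a nonzero prescribed mean.
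\end{remark}

\subsection{Proofs}\label{sec:proofs}

\subsubsection{Proof of Theorem~\ref{main}}
Part (ii) follows from the lower bound for $\lambda>\lambda_c$. Indeed, letting $\lambda\downarrow\lambda_c$ gives $E_{\lambda_c}\ge e_{\rm hom}$, and $E_\lambda$ is affine in $\lambda$. From now on let $\lambda>\lambda_c$ and $e=e_{\rm str}(\lambda)$. We construct a strict calibration at level $e$, first for $0\le u\le1$.

\step{Step 1: A family of extremals.}
For $a\ge0$, let $m_a(y)=(p,u)$ be the $C^1$ path that equals $(R(1)\sinh y,\,1)$ for $0\le y\le a$ and solves the Euler--Lagrange equations
\begin{equation}\label{EL}
p''=p+\lambda u',\qquad u''=W'(u)-\lambda p'
\end{equation}
for $y>a$. So $m_a$ runs along the obstacle and leaves it at time $a$. Throughout, $|m_a'|=V(m_a)$. Put
\[
Z=\int_0^y(\cL-e),\qquad H=\frac{p^2}2-\int_0^yZ .
\]
Then $H'=pp'-Z$ and $H''=p^2-(u')^2$. We use the variables
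\[
\chi=\frac{p'}p,\qquad w=-\frac{u'}p,\qquad \omega=\frac Rp,\qquad \eta=\frac{H'}{p^2}=\chi-\frac Z{p^2},\qquad g=\frac H{p^2}.
\]
They satisfy $\chi^2+w^2=1+\omega^2$ and
\begin{equation}\label{ode1}
\chi'=1-\lambda w-\chi^2,\qquad \eta'=1-w^2-2\chi\eta,\qquad g'=\eta-2\chi g,\qquad w'=\chi(\lambda-w)-\rho\omega ,
\end{equation}
where the last equation holds for $y>a$.

For $a>0$, let $y_a$ be the first time after $a$ at which $u=0$ or $H'=0$. We claim that $y_a<\infty$ and that
\begin{equation}\label{basic}
p>0,\qquad w>0,\qquad 0\le\eta\le\chi,\qquad 0<g\le\tfrac12\qquad\text{on }(a,y_a].
\end{equation}
By Lemma~\ref{oneD}(ii), $u''(a+)<0$. As long as $u'\le0$ and $y\le y_a$, Lemma~\ref{oneD}(iii) gives $Z\ge0$. Hence $0\le\eta\le\chi$ and $0<g\le\frac12$, and $p$ is nondecreasing. If moreover $w\le1$, then $\chi\ge\omega$ and
\[
w'\ge\omega(\lambda-1-\rho)>0 .
\]
So $w$ increases until it exceeds $1$, and it never returns to $1$. This proves the claim. Since $H''=p^2(1-w^2)$, it also shows that
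\begin{equation}\label{exit}
\eta(y_a)=0\quad\Longrightarrow\quad w(y_a)>1\ \text{ and }\ \eta'(y_a)<0 .
\end{equation}

\step{Step 2: Riccati inequalities.}
Let $J=\partial_am_a$ and $D=p'J_2-u'J_1$. With $\tau=y-a$ and $c_a=-u''(a+)>0$, we have $J(a)=0$ and $J'(a)=(0,c_a)$. Therefore
\begin{equation}\label{taylor}
J=c_a\big(\tfrac\lambda2\tau^2,\ \tau\big)+O(\tau^3),\qquad u'=-c_a\tau-\tfrac\lambda2p(a)\tau^2+O(\tau^3),\qquad D=c_ap'(a)\tau+O(\tau^2).
\end{equation}
As long as $D>0$, the map $(y,a)\mapsto m_a(y)$ is a local diffeomorphism, and we regard $Z$ and $H$ as functions of $(p,u)$. The first variation formula gives $\nabla Z=(p',u'+\lambda p)$. Thus $X=m_a'$ in the notation \eqref{defs}, and
\begin{equation}\label{onfield}
|X|=V,\qquad X\cdot\xi=Z/p,\qquad \eta=\chi k+wj,\qquad \nabla(Z/p)=(\eta,\ \lambda-w).
\end{equation}

Write $\partial_pX=(s,t)$ and $\partial_uX=(t+\lambda,r)$. Differentiating $|X|^2=V^2$, we get
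\begin{equation}\label{alg}
\chi s-wt=1,\qquad \chi(t+\lambda)-wr=\rho\omega,\qquad\text{and hence}\qquad w(w+t)=\omega^2+\chi(s-\chi).
\end{equation}
Differentiating \eqref{EL} with respect to $p$, and using Liouville's formula for $D$, we get
\begin{equation}\label{ode2}
s'=1-s^2-t^2,\qquad t'=-(s+r)t-\lambda s,\qquad D'=(s+r)D .
\end{equation}
We claim that
\begin{equation}\label{ric}
D>0,\qquad -w<t<0,\qquad 2\eta<s<1\qquad\text{on }(a,y_a].
\end{equation}

We first check this for small $\tau$. From $t=(J_2u''-u'J_2')/D$ and \eqref{taylor},
\[
t=-\frac{\lambda\tau}{2\chi}+O(\tau^2),\qquad w=(\lambda\chi-\rho\omega)\tau+O(\tau^2),\qquad s=\frac1\chi+O(\tau),
\]
with coefficients evaluated at $y=a$. There $\chi^2-\omega^2=1$, so $\lambda\chi-\rho\omega>\lambda(\chi-\omega)>\lambda/(2\chi)$. Moreover $1/\chi=\tanh a$, and
\begin{equation}\label{wall}
2\eta(a)=\frac2{\sinh^2a}\int_0^a\sinh^2y\,dy<\tanh a .
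\end{equation}
So \eqref{ric} holds for small $\tau$.

The bound $s<1$ is preserved by \eqref{ode2}. Suppose that one of the inequalities $t<0$, $t+w>0$, $s>2\eta$ fails for the first time while $D>0$. At that time:
\begin{itemize}[leftmargin=*]
\item If $t=0$, then $\chi s=1$ and $t'=-\lambda s<0$. This is impossible.
\item If $t=-w$, then $0\le\chi s=1-w^2=\chi^2-\omega^2$, so $w\le1$ and $\chi>0$. Also $wr=w'$ by \eqref{alg}. Hence
\[
(t+w)'=(\lambda-w)\frac{\chi^2+\omega^2}{\chi}-2\rho\omega\ \ge\ 2\omega(\lambda-1-\rho)>0 .
\]
This is impossible as well.
\item In the remaining case, $-w<t<0$ and $s=2\eta\le2\chi$. By \eqref{alg},
\[
(s-2\eta)'=(2w-t)(w+t)+s(\chi-s)\ >\ 2\chi(s-\chi)_++s(\chi-s)\ \ge\ 0,
\]
which is again impossible.
\end{itemize}
Thus $s$ and $t$ stay bounded, and by \eqref{alg} so does $r$ away from $y=a$. By \eqref{ode2}, $D$ cannot vanish. This proves \eqref{ric}.

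\step{Step 3: Estimates for the gradient of $H$.}
Differentiating $X\cdot\nabla H=pZ_p-Z$ gives
\begin{equation}\label{ode3}
k'=(1-k)s-\chi k+tj,\qquad j'=(t+\lambda)k-t-w-(r+\chi)j .
\end{equation}
From $H''=p^2-(u')^2$ and \eqref{taylor} we find $\partial_aH=O(\tau^3)$. Since $H_u=(p'\partial_aH-H'J_1)/D$, it follows that
\[
j=\frac{\lambda\eta}{2\chi}\tau+O(\tau^2),\qquad k=\frac\eta\chi+O(\tau).
\]
On the obstacle, that is for $0<y\le a$, we accordingly set $t=j=0$, $s=1/\chi$ and $k=\eta/\chi$. By \eqref{ode1}, the equation for $k$ in \eqref{ode3} holds there too. Put $A=w^2+\chi\eta$. We prove that, on $(0,y_a]$,
\begin{gather}
j\le w\eta,\qquad k\ge s\eta,\label{H1}\\
k\le\frac{A}{\chi^2+w^2},\label{H2}\\
k>g+\eta^2,\label{H3}\\
k^2+j^2\le k.\label{H4}
\end{gather}
On the obstacle, \eqref{H1} and \eqref{H2} are equalities, and \eqref{H4} holds because $0<\eta\le\chi$.

\smallskip
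\emph{Proof of \eqref{H1}.} Let $K=-tk-sj$. By \eqref{onfield} and \eqref{alg},
\[
\chi K=-t\eta-j,\qquad wK=k-s\eta .
\]
Equations \eqref{ode2} and \eqref{ode3} give $K'=-(s+r+\chi)K+sw-j$, that is,
\[
(DK)'=D\,(sw+t\eta).
\]
The right-hand side is positive by \eqref{ric}, and $DK\to0$ as $y\downarrow a$. So $K>0$, which gives $k>s\eta$ and $j\le-t\eta\le w\eta$.

\smallskip
\emph{Proof of \eqref{H2}.} Let $Y=w(1-k)+\chi j$, so that $wY=A-k(\chi^2+w^2)$. We have $Y>0$ for small $\tau$. At a zero of $Y$ the vector $\xi$ is parallel to $X$, so
\[
\xi=\frac{\chi-\eta}{\chi^2+w^2}\,(\chi,-w).
\]
At such a point, \eqref{ode1}, \eqref{ode3} and \eqref{alg} yield
\[
Y'=\lambda\eta+2(\chi-\eta)\Big(\lambda-\frac{w+\rho\omega\chi}{\chi^2+w^2}\Big).
\]
By the Cauchy--Schwarz inequality, $w+\rho\omega\chi\le\lambda(w+\omega\chi)\le\lambda(\chi^2+w^2)$. So $Y'\ge\lambda\eta>0$ at every zero in $(a,y_a)$. Hence there is no such zero, and $Y\ge0$ on $(a,y_a]$.

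\smallskip
\emph{Proof of \eqref{H3}.} As $y\to0$ we have $k\sim y^2/3$, $g\sim y^2/12$ and $\eta^2\sim y^2/9$. So \eqref{H3} holds initially. At a first time of equality we have $k=g+\eta^2<\frac34$, and the left derivative is
\[
(k-g-\eta^2)'=(1-k)(s-2\eta)+2\eta(A-k)+(t-w)j .
\]
The first term is positive by \eqref{ric} and \eqref{wall}. If $j\le0$, the other two terms are nonnegative, since $k\le A$ by \eqref{H2}. If $j>0$, their sum is at least
\[
2\eta(A-k)-2wj=2\eta(A-1)+2k(\chi-\eta)\ \ge\ 2\eta\big(w(w+t)+\eta(\chi-s)\big),
\]
where we used $k\ge s\eta$. This is nonnegative, because $w(w+t)\ge\chi(s-\chi)_+$ and $\eta\le\chi$. So the derivative is positive, a contradiction.

\smallskip
\emph{Proof of \eqref{H4}.} By continuity it suffices to consider $a<y<y_a$, where $\chi,w>0$. If $j\le0$, then $Y\ge0$ and $\eta\ge0$ read $\chi|j|\le w(1-k)$ and $w|j|\le\chi k$. Their product gives $j^2\le k(1-k)$. If $j>0$, we multiply $j\le w\eta$ by $wj=\eta-\chi k\le\eta(1-k)$. This gives $j^2\le\eta^2(1-k)\le k(1-k)$.

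\smallskip
By \eqref{onfield}, we have $q(T)=(k-k^2-j^2)T^2$ along the extremals. So \eqref{H3} and \eqref{H4} show that $0<g<k$ and $q\ge0$ there.

\step{Step 4: The region covered by the extremals.}
We parametrize the arc $m_a((a,y_a])$ by $u$. At fixed $u$,
\[
\partial_ap=D/|u'|>0,\qquad \partial_p\eta=(s-2\eta)/p>0 .
\]
Let $\bar u(a)\in[0,1)$ be the value of $u$ at $y_a$. By \eqref{basic} and \eqref{exit}, both stopping conditions are met transversally, so $y_a$ and $\bar u$ are continuous in $a$. Where $\bar u>0$, the implicit function theorem shows that $\bar u$ is smooth with negative derivative.

On the path $m_0$ we have $w\to\lambda-\rho(1)>1$ as $y\to0$, so $H'<0$ for small $y>0$. By continuity, $y_a\to0$ and $\bar u(a)\to1$ as $a\to0$. On the other hand, let $R^*=\max_{[0,1]}R$. Then $|m_a'|\le R^*+p$, and for $y\le y_a$
\[
H'=\int_0^yp^2-\int_0^y(u')^2\ \ge\ \frac{p^3}{3(R^*+p)}-(R^*+p).
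\]
This is positive for large $p$, so $\bar u(a)=0$ for large $a$. Consequently $\bar u$ decreases strictly from $1$ to $0$ on an interval $(0,a_*]$ and vanishes for $a\ge a_*$.

It follows that the arcs cover the set $\{0\le u<1,\ p\ge\bar P(u)\}$ exactly once. Here the curve $p=\bar P(u)$ consists of the endpoints $m_a(y_a)$ with $a\le a_*$. We have $\eta=0$ on this curve and $\eta>0$ to its right. The function $\bar P$ is smooth on $[0,1)$, extends continuously by $\bar P(1)=0$, and satisfies
\begin{equation}\label{slope}
\frac{d\bar P}{du}=-\frac\chi w+\frac{\partial_ap}{d\bar u/da}<-\frac\chi w\le0 .
\end{equation}
We set $P=\bar P(0)$ and
\[
\mathcal F=\{0\le u\le1,\ p>0,\ p\ge\bar P(u)\},\qquad \mathcal I=\{0\le u<1,\ 0<p<\bar P(u)\}.
\]
By the expansions in Steps 2 and 3, the functions $Z$ and $H$ are $C^1$ on $\mathcal F$, including the obstacle $u=1$.

\step{Step 5: The inner region.}
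Let $\phi(u)$ and $\bar w(u)$ be the values of $Z/p=p'$ and $w$ at the point $(\bar P(u),u)$. We define
\[
Z=\phi(u)\,p\qquad\text{in }\mathcal I .
\]
By \eqref{onfield}, $\phi_u=\lambda-\bar w$, and $Z$ is $C^1$ across the curve. We have $\bar w>1$ by \eqref{exit}. By Lemma~\ref{oneD}(iii), $\phi(0)\ge0$ and $\phi>0$ on $(0,1)$. The relation $|X|=V$ on the curve gives $R^2-\phi^2=(\bar w^2-1)\bar P^2$. In the notation of Lemma~\ref{linear}, this means that
\[
\phi<R,\qquad \Sigma=(\bar w^2-1)(\bar P^2-p^2)>0\qquad\text{in }\mathcal I .
\]

Next we show that
\begin{equation}\label{phi0}
\phi(0)=0 .
\end{equation}
Along any $H^1$ path in $\mathcal F\cup\mathcal I$,
\begin{equation}\label{weier}
\cL-e-\frac{d}{dy}Z(m)=\tfrac12|m'-X|^2+\tfrac12\big(V^2-|X|^2\big)\ge0 .
\end{equation}
We integrate this along the minimizer from Lemma~\ref{oneD}(i), for which $\int(\cL-e)=0$. Since $Z/p$ is nondecreasing in $p$, we get $0\ge Z(p(\ell),0)\ge\phi(0)p(\ell)$. This proves \eqref{phi0}.

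We extend $H$ to $\mathcal I$ as a constant along the solutions of
\begin{equation}\label{char}
\frac{dp}{du}=-\frac Mp,\qquad M=\frac{\bar w\phi p^2}{N},\qquad N=V^2-\phi^2 .
\end{equation}
On the curve $p=\bar P(u)$ we have $N=\bar w^2p^2$. So these solutions have slope $-\chi/w$ there, like the extremals. By \eqref{slope}, they enter $\mathcal I$ transversally as $u$ decreases, and they stay in $\mathcal I$. Since $H'=0$ at the end of each extremal, $H$ is $C^1$ across the curve.

The solutions issued from the curve fill a set $\{p_0(u)<p\le\bar P(u)\}$, where $p_0\ge0$ is their monotone limit as the starting point tends to $(0,1)$. Since $H\le\frac12\bar P^2$ at the starting point, $H$ tends to zero at $p=p_0(u)$. We put $H=0$ for $p\le p_0(u)$.

Where $p>p_0(u)$, we have $H_u=Mk$. This is the condition on $j$ in Lemma~\ref{linear}. Differentiating it in $p$ shows that, along \eqref{char},
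\[
\frac{d\log k}{du}=\frac{M_p}{p}=\frac{2\bar w\phi}{N}\Big(1-\frac{p^2}N\Big)\ \le\ \frac{2\bar w\phi}N=\frac{d\log g}{du}.
\]
So the inequality $0<g<k$, which holds on the curve, persists as $u$ decreases. For $Q=kV^2/N$ we obtain
\[
\frac{d\log Q}{du}=\frac{2\phi}N\Big(\lambda-\frac{\bar wp^2}{N}+\frac{\phi(M-R\rho)}{V^2}\Big)\ \ge\ \frac{2\phi}{N}\,(\lambda-1-\rho_+),
\]
where we used $N\ge\bar w^2p^2$ and $\phi R\le V^2$. The right-hand side is positive for $u>0$. On the curve, \eqref{H2} says that $Q\le1$. Hence $Q\le1$ in $\mathcal I$, and $Q$ is locally bounded away from $1$ there. For $p<p_0(u)$ we simply have $g=k=j=Q=0$. By Lemma~\ref{linear}, $\inf_Tq$ is locally bounded from below by positive constants in $\mathcal I$.

\step{Step 6: The outer region.}
To reflect $Z$ across $u=0$, we need $Z(p,0)=0$ for all $p$. By \eqref{phi0} this holds for $p\le P$, but $Z(p,0)>0$ for $p>P$. We therefore modify $Z$ and $H$ on the set
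\[
\mathcal O=\{Z>\lambda up\}.
\]
The function $Z/p-\lambda u$ has gradient $(\eta,-w)$ in $\mathcal F$ and $(0,-\bar w)$ in $\mathcal I$. So $\mathcal O\subset\mathcal F\cap\{p>P\}$. For $p>P$, let $U(p)$ be the zero of $u\mapsto Z/p-\lambda u$, and let $U(p)=1$ if there is none. Then $U$ is continuous and nondecreasing, $dU/dp=\eta/w$ where $U<1$, and $\mathcal O$ is the region below its graph. In $\mathcal O$ we replace $Z$ and $H$ by
\[
\tilde Z=\lambda up,\qquad \tilde H=H(p,U(p)).
\]
Then $\tilde\jmath=0$. With all untilded quantities evaluated at $(p,U(p))$, we have $\tilde g=g$ and
\[
\tilde k=k-\frac{\eta j}w\quad\text{if }U<1,\qquad\qquad \tilde k=k=\frac\eta\chi\quad\text{if }U=1 .
\]
In both cases \eqref{H1} and \eqref{H3} give
\begin{equation}\label{outer}
\tilde k-\tilde g\ \ge\ k-\eta^2-g>0 .
\end{equation}
If $U<1$, then $w^2\tilde k=kA-\eta^2$, and \eqref{H2} gives
\[
\tilde k\ \le\ 1-\frac{(\chi-\eta)^2}{\chi^2+w^2}=1-\frac{(Z/p)^2}{V^2}.
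\]
The same bound holds if $U=1$, since then $w=0$ and $0\le\eta\le\chi$. At $(p,U)$ we have $Z/p\ge\lambda U$. So Lemma~\ref{oneD}(ii) yields
\[
0<\tilde k\le1-\frac{\lambda^2u^2}{V(p,u)^2}\qquad\text{for }0\le u\le U(p).
\]
Thus Lemma~\ref{linear} applies with $\phi=\lambda u$ and $\bar w=0$. We conclude that $q\ge0$ and $|X|<V$ in $\mathcal O$.

\step{Step 7: The lower bound.}
We denote the modified functions by $Z$ and $H$ again. They are continuous on $[0,\infty)\times[0,1]$ and vanish at $p=0$. Outside finitely many monotone curves they are $C^1$, with $|X|\le V$ and $|\nabla H|\le p$. Hence they are locally Lipschitz.

Since $Z(p,0)=0$, we may extend $Z$ oddly and $H$ evenly in $u$. This preserves $g$ and $k$ and replaces $q(T)$ by $q(-T)$. By Steps 3, 5 and 6, the pair $(Z,H)$ is a calibration at level $e$.

It is strict. Near points of $\mathcal I$ we use the lower bound for $q$ from Step 5. Near all other points with $p>0$, the functions $g$ and $k-g$ are bounded from below by \eqref{H3}, \eqref{outer}, and the continuity of $k$ across $p=\bar P(u)$. Proposition~\ref{cal} now gives $E_\lambda\ge e$, and every pair with $E_\lambda=e$ is one-dimensional.

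\step{Step 8: Identification of the profile.}
Let $(u,h)$ be a periodic one-dimensional pair with energy $e$, and put $m=(p,u)=(-h',u)$. The function $p$ is continuous and has mean zero. On a maximal interval $I$ on which $p\ne0$, we may assume $p>0$ after reversing the variable. Since $|X|\le V$ almost everywhere, mollification gives $\cL-e\ge(Z\circ m)'$ almost everywhere in $I$. Hence $\int_I(\cL-e)\ge0$. On $\{p=0\}$ we have $\cL-e>0$. The total over a period is zero, so $\{p=0\}$ is a null set and $\cL-e=(Z\circ m)'$ almost everywhere on every such $I$.

By \eqref{weier}, the path $m|_I$ therefore avoids $\mathcal I$, $\mathcal O$ and their mirror images, where $|X|<V$. It lies in $\mathcal F\setminus\mathcal O$ and its mirror image, where it solves $m'=X(m)$. These two sets meet only at $(P,0)$. In particular, $u$ is nonincreasing on $I$, while $p$ increases for $u>0$ and decreases for $u<0$.

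Since $p$ vanishes at both ends of $I$, the path runs from $(0,1)$ through $(P,0)$ to $(0,-1)$. Off the obstacle, the only integral curve of $X$ in $\mathcal F$ that ends at $(P,0)$ is $m_{a_*}$. On the obstacle, $p'=V(p,1)$. So $m|_I$ consists of $m_*:=m_{a_*}|_{[0,y_{a_*}]}$ followed by its reflection.

All the intervals $I$ thus have length $2\ell_*$, where $\ell_*=y_{a_*}$. They tile the line, and the continuity of $u$ forces the sign of $p$ to alternate. So $(u,h)$ consists of stripes with profile $m_*$. This applies in particular to the stripes generated by any minimizing profile. Hence $m_*$ is the unique minimizing profile, and its stripes have energy $e$. \qed

\subsubsection{Proof of Corollary~\ref{aniso}}
After minimizing over $h$, the terms of $F/|\Omega|$ that contain $h$ become
\[
-\frac12\sum_{\zeta\ne0}\Big(\frac{\mathsf G\nu\cdot\nu}{(\mathsf L\nu\cdot\nu)^2}+\frac{\kappa|\zeta|^2}{(\mathsf L\nu\cdot\nu)^2}\Big)^{-1}|\zeta|^2|\hat u_\zeta|^2,\qquad \nu=\frac\zeta{|\zeta|}.
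\]
Replacing $\nu$ by $n$ does not increase this expression and yields the isotropic energy. The two energies agree on functions of $n\cdot x$. The claim follows from Theorem~\ref{main}. \qed

\subsubsection{Proof of Corollary~\ref{OK}}
The first claim follows from $|\zeta|^2+\gamma|\zeta|^{-2}\ge2\sqrt\gamma$. Let $\theta>2\sqrt\gamma$. Testing with $\cos(\gamma^{1/4}y)$ shows that $\inf\mathcal E_\delta\le-c_0$ for all $\delta$, where $c_0=(\theta-2\sqrt\gamma)/4$.

For small $\delta>0$, the potential in \eqref{yukawa} is convex and $e_{\rm hom}=0$. So Theorem~\ref{main}(i) provides a function $u_\delta$ of period $4\ell_\delta$, generated by a profile, such that $\mathcal E_\delta(u_\delta)\le-c_0$ and
\begin{equation}\label{compare}
\mathcal E_\delta(u_\delta)\le\mathcal E_\delta(u)\le\mathcal E_0(u)
\end{equation}
for every admissible $u$ with mean zero on every torus. The bound $\mathcal E_\delta(u_\delta)\le-c_0$ implies
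\[
\mean{u_\delta^2}\ge\frac{2c_0}\theta,\qquad \ell_\delta^{-2}\le\mean{(u_\delta')^2}\le\theta,\qquad \gamma\mean{u_\delta(\delta^2-\Delta)^{-1}u_\delta}\le\theta .
\]
On $(0,\ell_\delta)$ the function $u_\delta$ is nonincreasing with values in $[0,1]$. By Chebyshev's integral inequality, its coefficient with respect to $\cos(\pi y/2\ell_\delta)$ is at least $\frac4\pi\mean{u_\delta^2}$. The third bound then shows that $\ell_\delta$ stays bounded as $\delta\to0$.

Along a subsequence, $\ell_\delta$ converges in $(0,\infty)$ and $u_\delta(\ell_\delta\,\cdot)$ converges weakly in $H^1$. The limit defines a periodic function $u_*$ with $|u_*|\le1$ and mean zero. By lower semicontinuity, $\mathcal E_0(u_*)\le\liminf\mathcal E_\delta(u_\delta)$. Together with \eqref{compare}, this proves the claim. \qed

\end{document}
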